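\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newenvironment{proof}{\noindent\textit{Proof.} }{\hfill$\square$\par\medskip}
\newenvironment{rem}{\par\medskip\refstepcounter{prop}\noindent\theprop.\ \emph{Remark.} }{\par\medskip}

\begin{document}

\title{The distribution of Galois extensions with a finite general linear group over a function field of the defining characteristic}
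\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over a finite field $k$ with $Q$ elements and of characteristic $p$, and let $K$ be its function field. Given a finite group $G$, Malle's conjecture [M] predicts how many $G$-extensions of $K$ have bounded discriminant. Ellenberg, Satriano and Zureick-Brown [ESZ] attach a height to every representation $W$ of $G$ over $k$. If $\pi:Y\to X$ is the normalization of $X$ in a $G$-torsor, this height is, up to replacing $W$ by its dual,
$$H=Q^{-\deg\,(\pi_*\cO_Y\otimes W)^G}.$$
For a permutation representation, it is the square root of the norm of the discriminant. When $p$ divides $|G|$, Darda and Yasuda [DY1] conjecture that, outside a thin set, the number of torsors with $H\le B$ has order of magnitude $B^a(\log B)^{b-1}$. According to Bhargava's heuristic [B], the growth should be governed by the product over all places of the local masses, which are weighted counts of local torsors.

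The tame case is now rather well understood: see [W] for abelian groups, and [LL] for arbitrary groups over $k(t)$ with $k$ large. In the wild case there are infinitely many local torsors, and even the local masses are usually unknown. Global results exist for abelian $p$-groups ([La], [DY2]), for certain $p$-groups of nilpotency class $2$ ([GS]), and for extensions of degree at most $5$ (see [BSW]). Locally, one has the mass formulae of Serre [Se] and Bhargava [B] for symmetric groups, and recent results for metacyclic groups ([KM], [TY]). In particular, the only non-solvable group in this global list is $\mathfrak S_5$.

We treat here the group $G=\GL_n(E)$, for every $n\ge2$, every finite field $E$ of characteristic $p$ and every $K$, with the height of the natural representation. Put $\F_q=E\cap k$. We show that the number of connected $G$-torsors of height $H$ is asymptotic to $c\,H^{n(q-1)}$, with a power saving and with arbitrary prescribed behaviour at finitely many places (Theorem \ref{global}). If $E=\F_q$, for instance if $E=\F_p$, the constant is
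$$c=(q-1)\,\frac{|\Pic^0(X)|\,Q^{1-g}}{Q-1}\cdot
\frac{\zeta_X(2)\,\zeta_X(3)\cdots\zeta_X(n)}{\zeta_X(nq-n)\cdots\zeta_X(nq-1)}.$$
No assumption is made on the size of $p$ or of $k$, so that the simple groups $\GL_n(\F_2)$, $n\geq 3$, are counted over every global field of characteristic $2$. We also determine the local mass completely, as a rational function (Theorem \ref{local}), and we check that the exponent and the constant are those given by the product of the local masses (Proposition \ref{euler}). Other heights, such as the discriminant of the Galois extension, are not covered by our method.

The proof rests on the correspondence between Galois representations and Frobenius modules ([K]; see [LS] for vector bundles). The sheaf defining the height is the largest Frobenius-stable lattice, that is, a maximal model in the sense of Gardeyn [Ga]. We therefore count vector bundles $V$ endowed with a map from their Frobenius pull-back to $V$, and we sieve for the maximal ones. This follows the pattern of Davenport and Heilbronn [DH], with Frobenius maps in place of binary cubic forms. For a given $V$ these maps form a vector space, whatever the rank.

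\section{Galois representations and their models}

We fix a finite field $E$ of characteristic $p$, a subfield $\F_q$ of $E$ and an integer $n\ge1$, and we put $f=[E:\F_q]$ and $G=\GL_n(E)$. From now on, tensor products are over $\F_q$ unless they involve two sheaves. For an $\F_q$-algebra $L$, we denote by $\sigma$ the endomorphism $x\otimes e\mapsto x^q\otimes e$ of $L\otimes E$. The \emph{mass} of a collection of objects is the sum of $1/|\Aut|$ over their isomorphism classes.

\subsection{Frobenius modules}

Let $L\supset\F_q$ be a field and $L^s$ a separable closure. A \emph{representation of $L$} is a continuous representation $\rho$ of $\Gal(L^s/L)$ on a finite-dimensional $E$-vector space $W$. A \emph{Frobenius module} over $L$ is a finitely generated $L\otimes E$-module $M$ with a $\sigma$-linear endomorphism $\varphi$ whose image generates $M$. We recall the following classical consequence of Lang's theorem.

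\begin{prop}\label{katz}
The functor $\rho\mapsto M(\rho)=(L^s\otimes W)^{\Gal(L^s/L)}$, where $\varphi(x\otimes w)=x^q\otimes w$, is an equivalence between representations of $L$ and Frobenius modules over $L$. One has $\dim_LM(\rho)=\dim_{\F_q}W$.
\end{prop}

For $E=\F_q$, see [K], Proposition 4.1.1. The general case is obtained by considering objects with an action of $E$. The ring $L\otimes E$ is a product of fields, and $\sigma$ permutes the factors transitively because its ring of invariants is the field $E$. Hence $M(\rho)$ is free, of rank $\dim_EW$.

\subsection{Models over a local field}\label{locmod}

Let $\kappa\supset\F_q$ be a finite field, $F=\kappa((t))$ and $R=\kappa[[t]]\otimes E$. We write
\begin{equation}\label{rs}
\kappa\otimes E\cong(\kappa')^s,\qquad r=|\kappa'|,
\end{equation}
where $\kappa'$ is a field. Thus $R\cong\kappa'[[t]]^s$, $s\le f$ and $r\ge|\kappa|$. For an invertible element of $F\otimes E$, we denote by $\ord$ the sum of the valuations of its $s$ components. We have $\ord\sigma(x)=q\ord x$.

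Let $\rho$ be a representation of $F$ of dimension $n$. A \emph{model} of $\rho$ is a $\varphi$-stable $R$-lattice $V$ in $M(\rho)$. In a basis of $V$, one has $\varphi(v)=A\sigma(v)$, where $A\in M_n(R)$ is invertible over $F\otimes E$. Every such matrix occurs for some $\rho$, and a change of basis replaces $A$ by $u^{-1}A\sigma(u)$. We set
$$d(V)=d(A)=\ord\det A .$$
If $V\subset V'$ are two models, the change of basis formula gives
\begin{equation}\label{index}
d(V)=d(V')+(q-1)\length(V'/V).
\end{equation}
Let $\cO^s$ be the ring of integers of $F^s$, and put $V(\rho)=(\cO^s\otimes W)^{\Gal(F^s/F)}$.

\begin{lem}\label{models}
\begin{enumerate}
\item $V(\rho)$ is a model of $\rho$, and it contains all the others.
\item A model $V$ differs from $V(\rho)$ if and only if there is a $\varphi$-stable lattice $V'$ with $V\subsetneq V'\subset t^{-1}V$. This condition depends only on $A$ modulo $t^q$.
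\item If $A\in\GL_n(R)$, then $\rho$ is unramified, and it comes from the representation of $\kappa$ attached to the Frobenius module $V/tV$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $V(\rho)$ is stable under $\varphi$ and spans $M(\rho)$. It is finitely generated because $\rho$ factors through a finite extension. Let $(w_i)$ be an $\F_q$-basis of $W$. The iterates of $\sum x_i\otimes w_i$ under $\varphi$ are the $\sum x_i^{q^m}\otimes w_i$, and they are bounded only if all the $x_i$ are integral. An element of a model has bounded iterates, hence (1).

If $V\ne V(\rho)$, let $V'$ be minimal among the models strictly containing $V$. Then $V+tV'$ is a model, different from $V'$ by Nakayama's lemma, so that $tV'\subset V$. The converse follows from (1). Adding a multiple of $t^q$ to $A$ changes $\varphi(t^{-1}v)$ by an element of $V$, for every $v\in V$. This proves (2).

Finally, $W$ is the set of solutions of $A\sigma(v)=v$ with coordinates in $F^s\otimes E$. If $A\in\GL_n(R)$, this system defines a finite \'etale scheme over $\kappa[[t]]$, and (3) follows.
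\end{proof}

We call $V(\rho)$ the \emph{maximal model} and we write $d(\rho)=d(V(\rho))$. The isomorphism classes of models of $\rho$ are the orbits of the finite group $\Aut\rho$. Consequently, for any function $\alpha$ of the isomorphism class of a model,
\begin{equation}\label{orbits}
\sum_{[V]}\frac{\alpha(V)}{|\Aut(V,\varphi)|}=\sum_{[\rho]}\frac1{|\Aut\rho|}\sum_{V\subset M(\rho)}\alpha(V).
\end{equation}

\begin{rem}\label{vfunction}
Suppose that $E=\F_q$, and let $P$ be the matrix expressing a basis of $V(\rho)$ in a basis of $W$. Then $\sigma(P)=PA$, so the valuation of $\det P$ is $d(\rho)/(q-1)$. Thus $V(\rho)$ is the tuning module of Wood and Yasuda [WY], and $d/(q-1)$ is their $\mathbf v$-function, up to the choice between $W$ and its dual.
\end{rem}

\subsection{Models over a curve}\label{globmod}

In the global situation, we always take for $\F_q$ the largest field that embeds in both $E$ and $k$. Then $k'=k\otimes E$ is a field with $Q'=Q^f$ elements, and $X'=X\otimes E$ is a geometrically connected curve of genus $g$ over $k'$. Degrees on $X'$ are taken over $k'$, so that pulling back from $X$ preserves degrees. The endomorphism $\sigma$ of $X'$ multiplies them by $q$. When $E\subset k$, we simply have $X'=X$ and $Q'=Q$.

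Let $\rho$ be a representation of $K$ of dimension $n$. A \emph{model} of $\rho$ is a vector bundle $V$ on $X'$ with generic fibre $M(\rho)$ which is stable under $\varphi$. Up to isomorphism, the models of all such representations are the pairs $(V,\Phi)$ made of a vector bundle of rank $n$ on $X'$ and an injective map
$$\Phi:\sigma^*V\longrightarrow V .$$
The existence of $\Phi$ implies $\deg V\le0$. Formula (\ref{orbits}) remains valid. Moreover, the mass of any class of models is equal to $\sum_V|\Aut V|^{-1}\,\#\{\Phi\}$, where $V$ runs through the isomorphism classes of vector bundles, and $\Phi$ through the maps for which $(V,\Phi)$ is in the class.

For a closed point $x$ of $X$, let $\rho_x$ be the restriction of $\rho$ to the completion $K_x$, and define $R_x$, $r_x$, $s_x$ as in section \ref{locmod}. A model of $\rho$ induces a model of each $\rho_x$, and it can be modified at finitely many points by prescribing these local models. Let $\pi:Y\to X$ be the normalization of $X$ in the Galois extension cut out by $\rho$. The sheaf
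$$V(\rho)=(\pi_*\cO_Y\otimes W)^{\Gal(Y/X)}$$
is a vector bundle on $X'$ whose completions are the $V(\rho_x)$. It is therefore the only model that is maximal at every point. We put
$$h(\rho)=-\deg V(\rho),\qquad H(\rho)=Q'^{\,h(\rho)}.$$
As a bundle on $X$, the sheaf $V(\rho)$ has degree $-fh(\rho)$. So $H$ is the height of the introduction for the representation $k\otimes E^n$ of $G$. The divisor of $\det\Phi$ gives
\begin{equation}\label{product}
H(\rho)^{q-1}=\prod_x r_x^{\,d(\rho_x)}.
\end{equation}
The connected $G$-torsors over $K$ correspond to the representations whose image is the whole group $G$, which we call \emph{surjective}.

\section{The mass of the representations of a local field}

We keep the notation of section \ref{locmod}, and we compute the series
$$Z(T)=\sum_{[\rho]}\frac{T^{d(\rho)}}{|\Aut\rho|},$$
where $\rho$ runs through the representations of $F$ of dimension $n$.

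\subsection{Integration over matrices}

All Haar measures on matrix rings are normalized to have total mass $1$. Put $\gamma_m=\prod_{i=1}^m(1-r^{-i})$, so that $\GL_n(R)$ has measure $\gamma_n^s$. Note that $\gamma_m>1/4$.

\begin{lem}\label{measure}
Let $V$ be a model. The matrices of $\varphi$ in the various bases of $V$ form an open and compact subset of $M_n(R)$, of measure
$$\frac{\gamma_n^s\,r^{-nd(V)}}{|\Aut(V,\varphi)|}.$$
\end{lem}

\begin{proof}
This set is an orbit of $\GL_n(R)$ for the action $A\mapsto u^{-1}A\sigma(u)$, with stabilizer $\Aut(V,\varphi)$. Choose $m$ with $(q-1)m>d(V)$, and let $U=1+t^mM_n(R)$. Let $A$ be in the orbit and $w\in U$. The equation $u^{-1}A\sigma(u)=wA$ means that $u$ is fixed by
$$u\longmapsto A\sigma(u)A^{-1}w^{-1}.$$
If $u\equiv u'$ modulo $t^j$ with $j\ge m$, their images are congruent modulo $t^{qj-d(V)}$, and $qj-d(V)>j$. So this map is a contraction of $U$, and it has a unique fixed point. It follows that $U$ acts freely on the orbit, and that the $U$-orbit of $A$ is $UA$. This is an open set of measure ${\rm vol}(U)\,r^{-nd(V)}$. Since $U$ is normal, the whole orbit is the disjoint union of $[\GL_n(R):U]/|\Aut(V,\varphi)|$ such sets.
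\end{proof}

The matrices which are not invertible over $F\otimes E$ have measure zero. Hence there are finitely many classes of models with a given value of $d$, and
\begin{equation}\label{integration}
\sum_{[V]}\frac{\alpha(V)\,T^{d(V)}}{|\Aut(V,\varphi)|}=\gamma_n^{-s}\int_{M_n(R)}\alpha(A)\,(r^nT)^{d(A)}\,dA
\end{equation}
as formal power series. We shall also use the classical formula
\begin{equation}\label{hey}
\int_{M_m(\kappa'[[t]])}z^{\ord\det A}\,dA=\prod_{i=1}^m\frac{1-r^{-i}}{1-r^{-i}z},
\end{equation}
where $\ord$ is the valuation of $\kappa'((t))$. It follows by induction on $m$, since the first column is $t^j$ times a primitive vector with probability $(1-r^{-m})r^{-mj}$.

\subsection{A M\"obius function}

Consider the $R$-modules $S$ of finite length endowed with a $\sigma$-linear endomorphism $\varphi$; submodules are required to be stable under $\varphi$. Define $\mu(S)$ by $\mu(0)=1$ and
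\begin{equation}\label{moebius}
\sum_{S'\subset S}\mu(S')=0\qquad\text{for }S\ne0 .
\end{equation}
We use three standard facts on the M\"obius function of a finite lattice (see [R]). Its value between the two extreme elements vanishes unless the largest element is a join of atoms. It is multiplicative on products of lattices. For the lattice of subspaces of $\F_r^a$, this value is $(-1)^ar^{a(a-1)/2}$.

As $tS$ is always a submodule, simple modules are killed by $t$. So $\mu(S)=0$ unless $tS=0$. If $tS=0$, then $S$ is the direct sum of a part $S_0$ on which $\varphi$ is nilpotent and of a part $S_1$ on which $\varphi$ is bijective, and all its submodules decompose accordingly. Thus $\mu(S)=\mu(S_0)\mu(S_1)$ and $\Aut S=\Aut S_0\times\Aut S_1$. The factor $\mu(S_0)$ vanishes unless $\varphi=0$ on $S_0$. In that case, $S_0$ is determined by the dimensions $a_1,\dots,a_s$ of its components, and
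\begin{equation}\label{nilpotent}
\frac{\mu(S_0)}{|\Aut S_0|}=\prod_{j=1}^s\frac{(-1)^{a_j}r^{a_j(a_j-1)/2}}{|\GL_{a_j}(\kappa')|}.
\end{equation}
The part $S_1$ is a Frobenius module over $\kappa$. Let $m_b$ be the sum of $\mu(S_1)/|\Aut S_1|$ over the classes of Frobenius modules of rank $b$ over $\kappa$.

\begin{lem}\label{etale}
One has $m_0=1$, $m_1=-1$, and $m_b=0$ for $b\ge2$.
\end{lem}

\begin{proof}
By Proposition \ref{katz}, Frobenius modules over $\kappa$ are equivalent to $E$-vector spaces with an automorphism. Hence $m_b$ is the average of $\mu(E^b,\theta)$ over $\theta\in\GL_b(E)$. Let $N\ge1$, and average (\ref{moebius}) over the modules $(E^N,\theta)$, $\theta\in\GL_N(E)$. This group acts transitively on the subspaces of dimension $b$, and the stabilizer of one of them maps onto $\GL_b(E)$. So these subspaces contribute $m_b$ to the average. We obtain $m_0+\dots+m_N=0$ for every $N\ge1$.
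\end{proof}

\subsection{Computation of the mass}

By (\ref{moebius}), the sum of $\mu(V'/V)$ over the models $V'\supset V$ is $1$ if $V$ is maximal, and $0$ otherwise. We exchange the roles of $V$ and $V'$ by means of (\ref{orbits}), and we use (\ref{index}). This gives
$$Z(T)=\sum_{[V']}\frac{T^{d(V')}}{|\Aut(V',\varphi)|}\sum_{V\subset V'}\mu(V'/V)\,T^{(q-1)\length(V'/V)}.$$
The models $V\subset V'$ with $V'/V\cong S$ correspond to the surjections $V'\to S$ commuting with $\varphi$, modulo $\Aut S$. By (\ref{integration}),
\begin{equation}\label{sumS}
Z(T)=\sum_{[S]}\frac{\mu(S)}{|\Aut S|}\,T^{(q-1)\length S}\sum_{\lambda}\gamma_n^{-s}\int_{\Omega(\lambda)}(r^nT)^{d(A)}\,dA .
\end{equation}
Here $\lambda$ runs through all $R$-linear surjections $R^n\to S$, and $\Omega(\lambda)$ is the set of matrices $A$ such that $\lambda(Ae_i)=\varphi(\lambda(e_i))$ for each basis vector $e_i$.

Let $S=S_0\oplus S_1$ be as above, with $\varphi=0$ on $S_0$ and $S_1$ of rank $b$. The condition $A\in\Omega(\lambda)$ says that $\lambda\circ A$ is a prescribed linear map $R^n\to S$ with image $S_1$. It bears separately on the $s$ components of $A$. We may multiply $A$ on both sides by fixed elements of $\GL_n(R)$, since this changes neither $dA$ nor $d(A)$. The condition on the $j$-th component then becomes the following, with $a=a_j$: modulo $t$, the first $b$ rows are $(I_b\ \,0)$ and the next $a$ rows are zero.

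Dividing these $a$ rows by $t$ produces the factor $r^{-na}(r^nT)^a=T^a$. The condition on the first $b$ rows has measure $r^{-nb}$, and the Schur complement of the upper left block is uniformly distributed in $M_{n-b}(\kappa'[[t]])$. By (\ref{hey}), the integral over the $j$-th component is
$$T^a\,r^{-nb}\,\gamma_{n-b}\prod_{i=b}^{n-1}\frac1{1-r^iT}.$$
The number of choices for the $j$-th component of $\lambda$ is
$$\prod_{i=0}^{a+b-1}(r^n-r^i)=r^{nb}\,\frac{\gamma_n}{\gamma_{n-b}}\;r^{ab}\,|\GL_a(\kappa')|\binom{n-b}{a}_{\!r},$$
the last factor being a Gaussian binomial coefficient. We insert these two expressions and (\ref{nilpotent}) in (\ref{sumS}), and we sum over each $a_j$ with the identity
$$\sum_{a}(-1)^ar^{a(a-1)/2}\binom{n-b}{a}_{\!r}(r^bT^q)^a=\prod_{i=b}^{n-1}(1-r^iT^q).$$
The result is
$$Z(T)=\sum_{b=0}^n m_b\left(T^{(q-1)b}\prod_{i=b}^{n-1}\frac{1-r^iT^q}{1-r^iT}\right)^{\!s}.$$
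By Lemma \ref{etale}, only $b=0$ and $b=1$ contribute, and we obtain the following mass formula.

\begin{theo}\label{local}
Let $\kappa$ and $E$ be finite extensions of $\F_q$, and define $r$ and $s$ by (\ref{rs}). The $n$-dimensional representations of $\kappa((t))$ with coefficients in $E$ satisfy
$$\sum_{[\rho]}\frac{T^{d(\rho)}}{|\Aut\rho|}=\left(\Big(\frac{1-T^q}{1-T}\Big)^{s}-T^{(q-1)s}\right)\prod_{i=1}^{n-1}\Big(\frac{1-r^iT^q}{1-r^iT}\Big)^{s}.$$
In particular, if $E=\F_q$, then $r=|\kappa|$ and this series is
$$\frac{1-T^{q-1}}{1-T}\ \prod_{i=1}^{n-1}\frac{1-r^iT^q}{1-r^iT}.$$
\end{theo}

By Lemma \ref{measure}, the matrices defining a maximal model form a set of measure
\begin{equation}\label{delta}
\delta=\gamma_n^s\,Z(r^{-n})=\Big((1-r^{-nq})^s-(r^{n-nq}-r^{-nq})^s\Big)\prod_{i=1}^{n-1}(1-r^{i-nq})^s .
\end{equation}
We have $\delta>0$, and $1-\delta=O(r^{-2})$ as soon as $n\ge2$. For $s=1$, the formula reduces to $\delta=\prod_{i=1}^n(1-r^{i-nq})$.

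\begin{rem}
Let $E=\F_q$ and $n\ge2$. By Remark \ref{vfunction}, the total mass of [WY] for the sum of $m$ copies of the natural representation is $Z(r^{-m/(q-1)})$. It is finite exactly when $m>(n-1)(q-1)$. For $n=q=m=2$, we have $G=\mathfrak S_3$, the discriminant exponent of the cubic algebra is $2d$, and we find $1+r^{-1}+r^{-2}$, in agreement with [B].
\end{rem}

\section{Counting vector bundles with a Frobenius map}

We return to the notation of section \ref{globmod}. We assume that $n\ge2$, and we put $\nu=n(q-1)\ge2$. We write $Z_x$ and $\delta_x$ for the series $Z$ and the density (\ref{delta}) attached to $K_x$. For a reduced effective divisor $D$ on $X$, let $\omega(D)$ be the number of its points. For any positive integer $C$, a comparison with the $C$-th power of the zeta function gives
\begin{equation}\label{divisors}
\sum_{\deg D=e}C^{\omega(D)}\ll(e+1)^C\,Q^e .
\end{equation}
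Implied constants may depend on $X$, $E$, $n$ and on the local conditions fixed in section \ref{balanced}. We write $y^+=\max(y,0)$.

\subsection{Reduction theory}

Let $\cO(1)$ be the pull-back to $X'$ of a line bundle of degree $1$ on $X$, so that $\sigma^*\cO(1)=\cO(q)$. Consecutive Harder--Narasimhan slopes of an indecomposable bundle differ by at most $2g-2$. As $k'$ is finite, there is therefore a finite set $\mathcal S$ of vector bundles such that every vector bundle of rank $n$ on $X'$ can be written
$$V=\bigoplus_\alpha P_\alpha(-b_\alpha),\qquad P_\alpha\in\mathcal S .$$
We choose one such decomposition for each $V$. Repeating each $b_\alpha$ as many times as the rank of $P_\alpha$, we get integers $a_1\le\dots\le a_n$, which we call the \emph{type} of $V$. Each type belongs to $O(1)$ bundles, and $\sum a_i=-\deg V+O(1)$.

\begin{lem}\label{types}
Let $V$ and $V'$ be of types $(a_i)$ and $(a_i')$, and let $\ell\in\{0,1\}$.
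\begin{enumerate}
\item $\dim_{k'}\Hom((\sigma^\ell)^*V,V')=\sum_{i,j}(q^\ell a_j-a'_i)^++O(1)$.
\item $\log_{Q'}|\Aut V|=\sum_{i,j}(a_i-a_j)^++O(1)$.
\item If $(\sigma^\ell)^*V$ injects into $V'$, then $a_i'\le q^\ell a_i+O(1)$ for every $i$.
\item If $V$ is a model, then $a_1\ge-O(1)$. If it is a model of an irreducible representation, then $a_{j+1}\le qa_j+O(1)$ for every $j<n$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is the Riemann--Roch theorem for the twists of the finitely many bundles $(\sigma^\ell)^*P^\vee\otimes P'$, with $P,P'\in\mathcal S$. The quotient of $\End V$ by its radical is a product of at most $n$ matrix algebras over finite fields. So $|\Aut V|\ge4^{-n}|\End V|$, and (2) follows from (1).

There is a constant $c_0$ such that every map from $(\sigma^\ell)^*(P(-b))$ to $P'(-b')$ vanishes when $b'>q^\ell b+c_0$. The summands of $V$ with $b_\alpha\le a_i$ have total rank at least $i$, and their pull-backs are mapped into the summands of $V'$ with $b'_\beta\le q^\ell a_i+c_0$. This gives (3).

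For a model, (3) yields $a_1\le qa_1+O(1)$, hence the lower bound on $a_1$. If $a_{j+1}>\max(a_j,\,qa_j+c_0)$, the summands with $b_\alpha\le a_j$ form a $\varphi$-stable subbundle of rank $j$, and the representation is reducible. Since $a_j\le qa_j+O(1)$, this proves (4).
\end{proof}

In particular, the models of degree $-h$ have $O((h+2)^n)$ possible types. Say that a bundle of degree $-h$ is \emph{balanced} if $a_n-a_1\le h/4n$. In the rest of this section, $\varepsilon_h$ stands for any quantity which is $O\big(h^{O(1)}Q^{-h/4n}\big)$ as $h\to\infty$.

\begin{prop}\label{cusp}
The unbalanced vector bundles of rank $n$ and degree $-h$ have mass $\varepsilon_h$. The unbalanced models of degree $-h$ of irreducible representations have mass $\varepsilon_h\,Q'^{\,\nu h}$.
\end{prop}

\begin{proof}
There are $O((m+1)^n)$ bundles of degree $-h$ with $a_n-a_1=m$, and each has $\gg Q'^{\,m}$ automorphisms by Lemma \ref{types} (2). The first assertion follows.

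Using $y^+=y+(-y)^+$, we deduce from Lemma \ref{types} (1) and (2) that
$$\log_{Q'}\frac{|\Hom(\sigma^*V,V)|}{|\Aut V|}=\nu h-\sum_{i,j}\Big[(a_i-a_j)^+-(a_i-qa_j)^+\Big]+O(1).$$
Suppose that $V$ is a model of an irreducible representation. By Lemma \ref{types} (4), every bracket is at least $-O(1)$, and the bracket with $i=j+1$ is $a_{j+1}-a_j+O(1)$. The right-hand side is therefore at most $\nu h-(a_n-a_1)+O(1)$. It remains to sum over the types.
\end{proof}

\subsection{Models which are not maximal}

For a reduced effective divisor $D$ on $X$, let $w(h,D)$ be the mass of the models of degree $-h$ which are not maximal at any point of $D$.

\begin{prop}\label{tail}
For all $h\ge0$ and $e\ge0$,
$$\sum_{\deg D=e}w(h,D)\ll(h+2)^{O(1)}\,Q'^{\,\nu h}\,Q^{-e}.$$
\end{prop}

\begin{proof}
If $V$ is not maximal at $x$, it can be enlarged at $x$ in such a way that the quotient is simple. Then either $\varphi$ is bijective on this quotient, or $\varphi$ vanishes on it and it has length one. In the second case, say that $V$ is \emph{defective} at $x$. Let $w_0(h,D)$ be the mass of the models of degree $-h$ which are defective at every point of $D$. We first show that
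\begin{equation}\label{defective}
\sum_{\deg D=e}w_0(h,D)\ll(h+2)^{O(1)}\,Q'^{\,\nu h}\,Q^{-2e}.
\end{equation}

Let $(V,\Phi)$ be defective along $D$. Enlarging it at all the points of $D$, we get a model $V'$ and a factorization $\Phi=\Psi\circ\sigma^*\iota$, with injective maps
$$\iota:V\to V',\qquad \Psi:\sigma^*V'\to V .$$
Write $\deg V'=-h+e'$. Then $e'\le h$ and $Q'^{\,e'}=\prod_{x\in D}r_x\ge Q^e$. The pair $(\iota,\Psi)$ determines $(D,\Phi)$, and $\Aut V'$ acts freely on the pairs giving the same $(D,\Phi)$. The left-hand side of (\ref{defective}) is therefore at most
$$\sum_{V,V'}\frac{|\Hom(V,V')|\;|\Hom(\sigma^*V',V)|}{|\Aut V|\;|\Aut V'|},$$
where the sum is over the $(h+2)^{O(1)}$ pairs of bundles that occur in this way. By Lemma \ref{types} (1), the logarithm to the base $Q'$ of the numerator is
$$ne'+\sum_{i,j}(a_i'-a_j)^+\;+\;n\big(q(h-e')-h\big)+\sum_{i,j}(a_i-qa_j')^++O(1).$$
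By Lemma \ref{types} (3), we have $a_j'\le a_j+O(1)$ and $a_j\le qa_j'+O(1)$. Hence
$$(a_i'-a_j)^+\le(a_i'-a_j')^++O(1),\qquad(a_i-qa_j')^+\le(a_i-a_j)^++O(1).$$
By Lemma \ref{types} (2), the two sums over $(i,j)$ are thus absorbed by the denominator. Each term is $\ll Q'^{\,\nu(h-e')}\le Q'^{\,\nu h}Q^{-2e}$, which proves (\ref{defective}).

Now let $V$ be a model of degree $-h$ which is not maximal at any point of $D$. Write $D=D_0+D_1$, where $D_0$ consists of the points at which $V$ is defective, and put $e_i=\deg D_i$. At each $x\in D_1$, enlarge $V$ so that the quotient is a nonzero Frobenius module over the residue field $\kappa(x)$. This quotient is free over $\kappa(x)\otimes E$. We thus obtain a model $V_1$ of degree $-h_1$ with $0\le h_1\le h-e_1$, which is still defective along $D_0$.

Conversely, given $V_1$ and $D_1$, the model $V$ is determined by the choice, at each $x\in D_1$, of a quotient of $V_1/tV_1$ on which $\varphi$ is bijective. Such a quotient factors through the bijective part of $V_1/tV_1$. By Proposition \ref{katz}, the number of choices is at most the number $C$ of subspaces of $E^n$. Using (\ref{orbits}), then (\ref{divisors}) and (\ref{defective}), we find
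\begin{align*}
\sum_{\deg D=e}w(h,D)&\le\sum_{\substack{e_0+e_1=e\\ e_1\le h}}\ \sum_{\deg D_1=e_1}C^{\omega(D_1)}\sum_{h_1\le h-e_1}\ \sum_{\deg D_0=e_0}w_0(h_1,D_0)\\
&\ll(h+2)^{O(1)}\sum_{\substack{e_0+e_1=e\\ e_1\le h}}Q^{e_1}\,Q'^{\,\nu(h-e_1)}\,Q^{-2e_0}.
\end{align*}
As $Q'^{\,\nu}\ge Q^2$, the proposition follows.
\end{proof}

\subsection{Frobenius maps on a balanced bundle}\label{balanced}

Let $h$ be large and let $V$ be balanced of degree $-h$. Then $a_1\ge3h/4n-O(1)$, so that
$$qa_1-a_n\ge\frac{(3q-4)h}{4n}-O(1)\ge\frac{qh}{4n}-O(1).$$
Hence there is an integer $c_1\ge0$ such that $H^1\big(X',(\sigma^*V^\vee\otimes V)(-\Delta)\big)=0$ for every effective divisor $\Delta$ on $X$ with
\begin{equation}\label{level}
\deg\Delta\le\frac{qh}{4n}-c_1 .
\end{equation}
In particular,
\begin{equation}\label{RR}
|\Hom(\sigma^*V,V)|=Q'^{\,\nu h+n^2(1-g)}.
\end{equation}
We give this set the uniform probability. Choose a basis of $V$ over each $R_x$, and let $A_x\in M_n(R_x)$ be the matrix of $\Phi$. If $\Delta=\sum m_xx$ satisfies (\ref{level}), restriction to $\Delta$ is surjective. So the matrices $A_x$ modulo $t^{m_x}$ are independent and uniformly distributed.

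We first dispose of the small images. As in Shankar and Tsimerman's count of quintic fields [ST], we use many Frobenius elements at once.

\begin{lem}\label{image}
The probability that $\Phi$ is not injective is $O(Q^{-h/2n})$. The probability that $\Phi$ is injective and that the corresponding representation is not surjective is $\varepsilon_h$.
\end{lem}

\begin{proof}
Take a point $x$ of degree $\lfloor h/2n\rfloor-c_1$. If $\Phi$ is not injective, then $A_x$ is not invertible modulo $t$, an event of probability $O(Q^{-\deg x})$.

Let $\mathcal C$ be a conjugacy class of $G$. For a point $x$, consider the event that $A_x$ is invertible modulo $t$ and that the resulting representation of $\kappa(x)$ sends the Frobenius element into $\mathcal C$. By Proposition \ref{katz}, the matrices with this property form one orbit of $\GL_n(\kappa(x)\otimes E)$, with a stabilizer of order $|G|/|\mathcal C|$. So the event has probability at least $4^{-f}/|G|$. Let $x$ run through the points of degree $e=\lfloor h/4n\rfloor-c_1$. There are $\gg Q^e/e$ of them, and the events are pairwise independent by (\ref{level}). By Chebyshev's inequality, the probability that none occurs is $O(eQ^{-e})$. If one occurs, the image of the representation meets $\mathcal C$, by Lemma \ref{models} (3). Finally, a subgroup of a finite group which meets every conjugacy class is the whole group.
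\end{proof}

Fix now a finite set $\Sigma$ of closed points of $X$ and, for each $x\in\Sigma$, a representation $\tau_x$ of $K_x$ of dimension $n$. Put
$$\mathbf p_x(\tau_x)=\frac{r_x^{-nd(\tau_x)}}{|\Aut\tau_x|\;Z_x(r_x^{-n})}.$$
For $x\in\Sigma$, we require $A_x$ to be a matrix of $V(\tau_x)$. By Lemma \ref{measure}, this is a condition modulo a fixed power of $t$, of density $\delta_x\mathbf p_x(\tau_x)$. For $x\notin\Sigma$, call $A_x$ \emph{bad} if it satisfies the condition of Lemma \ref{models} (2). This makes sense for every matrix; it is a condition modulo $t^q$, of density $1-\delta_x$.

An injective $\Phi$ is bad at finitely many points. It defines a model which is maximal outside $\Sigma$ exactly when it is bad nowhere, and the indicator function of this property is
\begin{equation}\label{sieve}
\sum_D(-1)^{\omega(D)}\,\mathbf 1\big(A_x\text{ is bad for all }x\in D\big),
\end{equation}
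where $D$ runs through the reduced effective divisors disjoint from $\Sigma$. We cut this sum at $\deg D=z$, where $z=\lfloor h/4n\rfloor-c_2$. The integer $c_2$ is chosen so that, for $\deg D\le z$, the divisor $qD$ together with the moduli of the conditions at $\Sigma$ satisfies (\ref{level}).

For $\deg D\le z$, the probability that $\Phi$ satisfies the conditions at $\Sigma$ and is bad along $D$ is then exactly
$$\prod_{x\in\Sigma}\delta_x\mathbf p_x(\tau_x)\ \prod_{x\in D}(1-\delta_x).$$
There are $O(Q^z)$ such divisors. By Lemma \ref{image}, discarding the non-injective maps changes the sum of these terms by $O(Q^{z-h/2n})=\varepsilon_h$. Since $1-\delta_x=O(Q^{-2\deg x})$, estimate (\ref{divisors}) shows that
$$\sum_{\deg D\le z}(-1)^{\omega(D)}\prod_{x\in D}(1-\delta_x)=\prod_{x\notin\Sigma}\delta_x+\varepsilon_h .$$
So the part $\deg D\le z$ of (\ref{sieve}), restricted to the injective maps satisfying the conditions at $\Sigma$, has expectation
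\begin{equation}\label{expectation}
\prod_x\delta_x\ \prod_{x\in\Sigma}\mathbf p_x(\tau_x)+\varepsilon_h ,
\end{equation}
uniformly in the balanced bundle $V$.

\subsection{Summation over the bundles}

By Siegel's formula ([HN], [DR]), the vector bundles of rank $n$ and of any given degree on $X'$ have mass
$$\frac{|\Pic^0(X')|}{Q'-1}\;Q'^{\,(n^2-1)(g-1)}\,\zeta_{X'}(2)\cdots\zeta_{X'}(n).$$
By Proposition \ref{cusp}, the balanced ones have the same mass up to $\varepsilon_h$. We multiply this mass by (\ref{RR}) and by (\ref{expectation}). The product differs from the mass of the surjective representations with $h(\rho)=h$ and $\rho_x\cong\tau_x$ for $x\in\Sigma$ by three terms:
\begin{enumerate}
\item[(1)] the part $\deg D>z$ of (\ref{sieve}), which is bounded by Proposition \ref{tail};
\item[(2)] the balanced models of non-surjective representations, which are bounded by Lemma \ref{image};
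\item[(3)] the unbalanced models of surjective, hence irreducible, representations, which are bounded by Proposition \ref{cusp}.
\end{enumerate}
Each of them is $\varepsilon_h\,Q'^{\,\nu h}$. The automorphism group of a surjective representation is $E^\times$, and $\varepsilon_h=O(Q^{-h/5n})$. This establishes our main result.

\begin{theo}\label{global}
Let $K$ be a global field of characteristic $p$ with constant field $k$, let $E$ be a finite field of characteristic $p$, let $\F_q=E\cap k$, and let $n\ge2$. Let $\Sigma$ be a finite set of places and, for $x\in\Sigma$, let $\tau_x$ be a representation of $K_x$ of dimension $n$ over $E$. As $h\to\infty$, the number of conjugacy classes of continuous surjections $\rho:\Gal(K^s/K)\to\GL_n(E)$ such that $h(\rho)=h$ and $\rho_x\cong\tau_x$ for all $x\in\Sigma$ is
$$c\ \prod_{x\in\Sigma}\mathbf p_x(\tau_x)\ \,Q'^{\,n(q-1)h}\,\Big(1+O\big(Q^{-h/5n}\big)\Big),$$
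where
$$c=(|E|-1)\,\frac{|\Pic^0(X')|\;Q'^{\,1-g}}{Q'-1}\ \zeta_{X'}(2)\cdots\zeta_{X'}(n)\ \prod_x\delta_x\;>\;0 .$$
\end{theo}

\section{Malle's conjecture for $\GL_n(E)$ in the defining characteristic}

The non-surjective representations come from proper subgroups of $G$, and they make up the thin set to be removed. Summing Theorem \ref{global} over $h$ gives an estimate of the shape conjectured in [DY1], with $a=n(q-1)$ and $b=1$.

\begin{cor}
For every global field $K$ of characteristic $p$, every finite field $E$ of characteristic $p$ and every $n\ge2$, the number of connected $\GL_n(E)$-torsors over $K$ with $H\le B$ is $\asymp B^{n(q-1)}$ as $B\to\infty$. Their localizations at finitely many given places become independent, with distributions $\mathbf p_x$.
\end{cor}

We now compare with the local prediction. In view of (\ref{product}), Bhargava's heuristic replaces the series $\sum_\rho|\Aut\rho|^{-1}H(\rho)^{-(q-1)u}$ by the Euler product
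$$\mathcal D(u)=\prod_xZ_x(r_x^{-u}).$$

\begin{prop}\label{euler}
The product $\mathcal D(u)$ converges for ${\rm Re}\,u>n$. It extends meromorphically to a larger half-plane, with a simple pole at $u=n$, and the constant of Theorem \ref{global} is
$$c=(|E|-1)\,\lim_{u\to n}\big(1-Q'^{\,n-u}\big)\,\mathcal D(u).$$
\end{prop}

\begin{proof}
Above $x$, the curve $X'$ has $s_x$ points, each with a residue field of cardinality $r_x$. By Theorem \ref{local},
$$\mathcal D(u)=\prod_{i=0}^{n-1}\zeta_{X'}(u-i)\ \prod_x\beta_x(u),$$
where $\beta_x(u)$ is the value at $T=r_x^{-u}$ of the polynomial
$$\Big((1-T^q)^{s_x}-(T^{q-1}-T^q)^{s_x}\Big)\prod_{i=1}^{n-1}(1-r_x^iT^q)^{s_x}.$$
The product of the $\beta_x$ converges absolutely for ${\rm Re}\,u>\max\big(n/q,\,1/(q-1)\big)$, and this bound is smaller than $n$. By (\ref{delta}), $\beta_x(n)=\delta_x$. The pole comes from the factor $\zeta_{X'}(u-n+1)$, and the class number formula gives
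$$\lim_{v\to1}\big(1-Q'^{\,1-v}\big)\zeta_{X'}(v)=\frac{|\Pic^0(X')|\;Q'^{\,1-g}}{Q'-1}.$$
The formula for $c$ follows.
\end{proof}

When $E\subset k$, every $s_x$ is equal to $1$, and the product of the $\delta_x$ is a product of inverse zeta values.

\begin{cor}
Suppose that $k$ contains $\F_q$, and let $n\ge2$. The number of connected $\GL_n(\F_q)$-torsors over $K$ of height $Q^h$ is
$$(q-1)\,\frac{|\Pic^0(X)|\,Q^{1-g}}{Q-1}\cdot\frac{\zeta_X(2)\cdots\zeta_X(n)}{\zeta_X(nq-n)\cdots\zeta_X(nq-1)}\ Q^{n(q-1)h}\,\Big(1+O\big(Q^{-h/5n}\big)\Big).$$
\end{cor}

\begin{rem}
Let $K$ be any global field of characteristic $2$. For $\GL_2(\F_2)=\mathfrak S_3$, the permutation representation is the sum of the natural and the trivial representations, so that $H^2$ is the norm of the discriminant of the cubic field. The quotient of zeta values is then $1/\zeta_X(3)$, as in the Davenport--Heilbronn theorem ([DH], [DW], [BSW]). For $\GL_4(\F_2)\cong\mathfrak A_8$, the number of connected torsors of height $H=Q^h$ is asymptotic to
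$$\frac{|\Pic^0(X)|\,Q^{1-g}}{Q-1}\cdot\frac{\zeta_X(2)\,\zeta_X(3)}{\zeta_X(5)\,\zeta_X(6)\,\zeta_X(7)}\ H^4 .$$
\end{rem}

\section*{References}

\begin{enumerate}
\item[{[B]}] \textsc{M. Bhargava}: \emph{Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants}, Int. Math. Res. Not. (2007), rnm052.

\item[{[BSW]}] \textsc{M. Bhargava}, \textsc{A. Shankar}, \textsc{X. Wang}: \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

\item[{[DH]}] \textsc{H. Davenport}, \textsc{H. Heilbronn}: \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A {\bf322} (1971), 405--420.

\item[{[DR]}] \textsc{U.V. Desale}, \textsc{S. Ramanan}: \emph{Poincar\'e polynomials of the variety of stable bundles}, Math. Ann. {\bf216} (1975), 233--244.

\item[{[DW]}] \textsc{B. Datskovsky}, \textsc{D.J. Wright}: \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. {\bf386} (1988), 116--138.

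\item[{[DY1]}] \textsc{R. Darda}, \textsc{T. Yasuda}: \emph{The Batyrev--Manin conjecture for DM stacks II}, arXiv:2502.07157.

\item[{[DY2]}] \textsc{R. Darda}, \textsc{T. Yasuda}: \emph{Counting torsors for wild abelian groups}, arXiv:2505.12784.

\item[{[ESZ]}] \textsc{J.S. Ellenberg}, \textsc{M. Satriano}, \textsc{D. Zureick-Brown}: \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma {\bf11} (2023), e14.

\item[{[Ga]}] \textsc{F. Gardeyn}: \emph{The structure of analytic $\tau$-sheaves}, J. Number Theory {\bf100} (2003), 332--362.

\item[{[GS]}] \textsc{F. Gundlach}, \textsc{B. Seguin}: \emph{Counting two-step nilpotent wildly ramified extensions of function fields}, preprint, 2025.

\item[{[HN]}] \textsc{G. Harder}, \textsc{M.S. Narasimhan}: \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. {\bf212} (1975), 215--248.

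\item[{[K]}] \textsc{N.M. Katz}: \emph{$p$-adic properties of modular schemes and modular forms}, in: Modular functions of one variable III, Lecture Notes in Math. {\bf350}, Springer, 1973, 69--190.

\item[{[KM]}] \textsc{J. Kl\"uners}, \textsc{R. M\"uller}: \emph{Counting Frobenius extensions over local function fields}, arXiv:2604.02152.

\item[{[La]}] \textsc{T. Lagemann}: \emph{Distribution of Artin--Schreier--Witt extensions}, J. Number Theory {\bf148} (2015), 288--310.

\item[{[LL]}] \textsc{A. Landesman}, \textsc{I. Levy}: \emph{Homological stability for Hurwitz spaces and applications}, preprint, 2025.

\item[{[LS]}] \textsc{H. Lange}, \textsc{U. Stuhler}: \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. {\bf156} (1977), 73--83.

\item[{[M]}] \textsc{G. Malle}: \emph{On the distribution of Galois groups, II}, Experiment. Math. {\bf13} (2004), 129--135.

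\item[{[R]}] \textsc{G.-C. Rota}: \emph{On the foundations of combinatorial theory I. Theory of M\"obius functions}, Z. Wahrscheinlichkeitstheorie {\bf2} (1964), 340--368.

\item[{[Se]}] \textsc{J.-P. Serre}: \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris S\'er. A {\bf286} (1978), 1031--1036.

\item[{[ST]}] \textsc{A. Shankar}, \textsc{J. Tsimerman}: \emph{Counting $S_5$-fields with a power saving error term}, Forum Math. Sigma {\bf2} (2014), e13.

\item[{[TY]}] \textsc{J. Tavernier}, \textsc{T. Yasuda}: \emph{The McKay correspondence and local heights for wild-by-tame split metacyclic groups}, arXiv:2605.04697.

\item[{[W]}] \textsc{D.J. Wright}: \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. {\bf58} (1989), 17--50.

\item[{[WY]}] \textsc{M.M. Wood}, \textsc{T. Yasuda}: \emph{Mass formulas for local Galois representations and quotient singularities I: a comparison of counting functions}, Int. Math. Res. Not. (2015), 12590--12619.
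\end{enumerate}

\end{document}
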